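\documentclass[11pt]{article}
\usepackage{fullpage,times,amsthm,amsmath,amssymb}
\usepackage[authoryear]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Est}{\operatorname{Est}}
\newcommand{\ip}[1]{\langle#1\rangle}

\title{Beyond $n+\sqrt{n\kappa}$ for Finite-Sum Problems\\ with Linear Predictors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Accelerated variance-reduced methods minimize an average of $n$ smooth convex functions, with condition number $\kappa$, using about $n+\sqrt{n\kappa}$ gradients per digit of accuracy. Arjevani and Shamir showed that Hessians do not improve on this for a broad class of methods. They conjectured that in dimension $d<n$, choosing the individual functions adaptively might allow $n$ to be replaced by $d$. Such a bound has been available for quadratic and nearly quadratic losses. We prove it for regularized empirical risk minimization with linear predictors and \emph{arbitrary} smooth convex losses, counting all computation: $\Ot(n+\sqrt{d\kappa})$ operations on $d$-dimensional vectors suffice per digit. More precisely, the second term is the trace of the square root of the data covariance, in units of the regularizer. It can be as small as $\sqrt{\kappa}$, regardless of the dimension. The main new tool is an accelerated method which is damped on all time scales, and can therefore reuse a noisy gradient estimate for many steps.
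\end{abstract}

\section{Introduction}

We study the finite-sum problem
\begin{equation}\label{eq:obj}
\min_{w\in\R^d}F(w)=\frac1n\sum_{i=1}^n\ell_i(\ip{x_i,w})+\frac\lambda2\|w\|^2,
\end{equation}
where each loss $\ell_i:\R\to\R$ is convex and has a $\mu$-Lipschitz derivative. Logistic, ridge and Huber regression, as well as smoothed support vector machines, all take this form. We write
\[
\Sigma=\frac\mu n\sum_{i=1}^nx_ix_i^\top,\qquad\kappa=\frac{\tr\Sigma}{\lambda},
\]
so $\kappa$ is the usual condition number $\mu/\lambda$ when the $x_i$ are unit vectors.

For about a decade, the benchmark for this problem has been
\begin{equation}\label{eq:old}
\Oc\big((n+\sqrt{n\kappa})\log(1/\epsilon)\big)
\end{equation}
individual gradients, each costing $\Oc(d)$ time \citep{SZ16,AZ17}. For general finite sums, first-order methods cannot do better \citep{WS16}. However, the Hessians of the losses in (\ref{eq:obj}) have rank one, and it is natural to try to exploit them.

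\citet{AS17} examined this possibility. They proved that a large class of second-order methods remains subject to (\ref{eq:old}), if the indices $i$ are chosen obliviously or the dimension is very large. They left open what adaptive index selection can achieve when $d<n$, and conjectured that the gain is to replace $n$ by $d$. They also asked whether the linear-predictor structure, or finer spectral information, can help.

The evidence so far concerns problems which are essentially quadratic. For least squares, one can sample $\Ot(d)$ rows by their leverage scores and accelerate on the sample, which gives $\Ot(n+\sqrt{d\kappa})$ \citep{ABH17,AKK20}. With general losses, the relevant rows depend on the current point. A row with no curvature now may be the only one that matters a few steps later, and no sample chosen in advance will contain it.

In this paper we remove this obstacle. Our contributions are as follows:
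\begin{itemize}
\item We give a momentum method for a single smooth and strongly convex function, which keeps the accelerated rate (up to a logarithmic factor) even though its gradient errors persist for many steps. It also guarantees that the total Bregman divergence travelled, summed over all dyadic time scales, is at most a logarithmic factor times the initial suboptimality.
\item Our main result is that (\ref{eq:obj}) can be solved with
\[
\Ot\left(\Big(n+\frac{\tr\Sigma^{1/2}}{\sqrt\lambda}\Big)\log\frac1\epsilon\right)\;\le\;\Ot\left(\big(n+\sqrt{\min\{n,d\}\,\kappa}\big)\log\frac1\epsilon\right)
\]
vector operations, for all smooth convex losses and from any initial suboptimality. This attains the conjectured improvement for linear predictors. It needs no lower bound on the curvature of the losses, and no Lipschitz or self-concordance condition on their Hessians.
\item As a consequence, for Lipschitz losses such as the hinge loss, the familiar bound $\Ot(n+\sqrt n/\epsilon)$ improves to $\Ot(n+\sqrt d/\epsilon)$ vector operations.
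\end{itemize}

Sec.~\ref{sec:single} presents the momentum method, and Sec.~\ref{sec:main} the main result. Sec.~\ref{sec:related} compares it with earlier work, and Sec.~\ref{sec:summary} discusses what remains open. All proofs are in Appendix~\ref{app}.

\section{Strongly Convex and Smooth Optimization with Reused Gradient Estimates}\label{sec:single}

We start with a single function $G:\R^d\to\R$, which is $1$-smooth and $\lambda$-strongly convex, with minimizer $w^\star$. Define
\[
D(u,w)=G(u)-G(w)-\ip{\nabla G(w),u-w},\qquad \Ec(w)=\ip{\nabla G(w),w-w^\star}.
\]
Note that $\Ec(w)=G(w)-G(w^\star)+D(w^\star,w)$. Let $K$ be the smallest positive integer with $2^K\ge4000\sqrt{K/\lambda}$, and set
\[
T=2^K,\qquad c=\frac1{16K},\qquad\eta=\frac c{100}.
\]

The method computes one exact gradient. Afterwards it only sees estimates of gradient differences. An estimate of \emph{level} $j$ will remain in use for about $2^j$ steps, and must satisfy the following.

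\begin{assumption}[Difference Estimates]\label{as:est}
A call $\Est_j(w,a)$, where $0\le j<K$, returns $\nabla G(w)-\nabla G(a)+e+\zeta$. Conditioned on the past, $\E e=\E\zeta=0$, and
\begin{itemize}
\item $\E\|\zeta\|^2\le\eta^24^{-j}D(w,a)$;
\item there is a random $R\ge0$ with $\E R\le\eta D(w,a)$, such that $|\ip{e,u-w}|\le\eta D(u,w)+R$ for all $u\in\R^d$.
\end{itemize}
\end{assumption}

Only $\zeta$ has to shrink with the level. The part $e$ may be much larger, as long as it lies in directions where $G$ is curved. This is the kind of error produced by sampling a few rows. The decomposition is used only in the analysis.

The method draws independent levels $J_1,J_2,\ldots\in\{0,\ldots,K\}$ with $\Pr(J_t\ge j)=2^{-j}$, and sets $J_0=K$. We let $t_j$ denote the last time $s\le t$ with $J_s\ge j$. Start from $w_0$, with $v_0=h_0=0$ and $g_0=\nabla G(w_0)$. For $t=0,1,\ldots$, do the following:
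\begin{enumerate}
\item If $t\ge1$, draw $J_t$. If $J_t=K$, set $\tau=t$ and return $w_\tau$. Otherwise let $p=t_{J_t+1}$, and compute
\[
h_t=\Est_0(w_t,w_{t-1}),\qquad g_t=g_p+\Est_{J_t}(w_t,w_p).
\]
\item Let $\Phi_t=g_t+c\sum_{j=1}^K(g_t-g_{t_j})+2h_t$. With $m_0=\cdots=m_{K-1}=1$ and $m_K=64K$, define $v_{t+1}$ by
\begin{equation}\label{eq:upd}
32\sum_{j=0}^Km_j2^{-j}(v_{t+1}-v_{t_j})=-\Phi_t,
\end{equation}
and set $w_{t+1}=w_t+v_{t+1}$.
\end{enumerate}
Keeping only $j=0$ and $j=K$ in (\ref{eq:upd}), with $\Phi_t=\nabla G(w_t)$, gives the heavy-ball method. The other terms pull the velocity towards its past values and extrapolate the gradient, on every dyadic time scale.

\begin{theorem}\label{thm:single}
Under Assumption~\ref{as:est},
\[
\E\,G(w_\tau)\le G(w_0)\qquad\text{and}\qquad\E\,\Ec(w_\tau)\le\tfrac14\Ec(w_0).
\]
The expected number of calls of level $j$ is at most $2T2^{-j}$. The expected sum of $D(w,a)$ over all calls $\Est_j(w,a)$ is at most $32K\,(G(w_0)-G(w^\star))$.
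\end{theorem}

The last statement is what we will need most. There are about $1/\sqrt\lambda$ calls, and a single one may span a divergence as large as the initial suboptimality. Yet their sum is only a logarithmic factor larger. Hence, we can afford an estimator whose cost grows linearly with $D(w,a)$.

\section{Complexity Bounds for Finite-Sum Problems with Linear Predictors}\label{sec:main}

We now return to (\ref{eq:obj}). Oracle calls alone would be a weak measure here, since a single pass reveals all the $x_i$. We therefore count all the work. A \emph{vector operation} is an inner product or a linear combination of two vectors in $\R^d$, a draw of a Gaussian vector, or an evaluation of $\ell_i$ and $\ell_i'$ at one point. Scalar operations (exact arithmetic, elementary functions and standard random variables) are counted as well. The runtime is thus $\Oc(d)$ times the count, assuming that the losses are cheap to evaluate. The notation $\Ot$ hides factors polylogarithmic in $n$, $d$ and $2+\kappa$.

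\begin{theorem}\label{thm:main}
There is a randomized algorithm which, for any instance of (\ref{eq:obj}) and any $\epsilon\in(0,1/2)$, returns a point $w$ with
\[
F(w)-\min F\le\epsilon\,(F(0)-\min F),
\]
using an expected number of vector operations at most
\[
\Ot\left(\Big(n+\frac{\tr\Sigma^{1/2}}{\sqrt\lambda}\Big)\log\frac1\epsilon\right).
\]
\end{theorem}

By Cauchy--Schwarz, $\tr\Sigma^{1/2}/\sqrt\lambda\le\sqrt{\operatorname{rank}(\Sigma)\,\kappa}$. So up to logarithms, the bound is never worse than (\ref{eq:old}), and the runtime is at most $\Ot\big((nd+d^{3/2}\sqrt\kappa)\log(1/\epsilon)\big)$. This is nearly linear in the size of dense data for all $\kappa\le n^2/d$, whereas (\ref{eq:old}) requires $\kappa\le n$. If the $k$-th eigenvalue of $\Sigma$ is $\Oc(\tr\Sigma/k^2)$, the count is $\Ot(n+\sqrt\kappa)$ per digit in any dimension. This is what accelerated gradient descent would pay if a full gradient cost one vector operation. The algorithm does not need to know the spectrum.

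The proof has three steps. First, we replace each loss by a sum of logarithmically many smoothed hinges. The replacement is accurate only up to a constant factor, relative to the current linear lower bound on the loss. Still, minimizing it halves the duality gap. After scaling, we obtain a function
\begin{equation}\label{eq:reg}
G(w)=\sum_{l=1}^N\psi_l(\ip{x_l,w})+\ip{b,w}+\frac\lambda2\|w\|^2,\qquad\psi_l''=\rho_l^{-2},\quad\rho_l\ge1,\quad\rho_l\text{ is $1$-Lipschitz}.
\end{equation}
We call this a \emph{regular sum}. Both $N$ and the initial suboptimality are $\Ot(n)$. One should think of $\rho_l(s)$ as the distance from $s$ to the hinge. A row cannot approach its hinge unnoticed, since its curvature grows on the way.

Second, we estimate $\nabla G(w)-\nabla G(a)$. Only $\Ot(1+D(w,a))$ rows move by a noticeable fraction of their $\rho_l$. A sketch finds these rows without reading the others, and we treat them exactly. The remaining rows are sampled according to their displacement and their current ridge leverage score. This meets Assumption~\ref{as:est} at level $j$, at a cost of $\Ot(1+D(w,a)+2^j\tr\Sigma^{1/2})$ in the normalization of Sec.~\ref{sec:single}.

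Third, Thm.~\ref{thm:single} adds up these costs. The divergences sum to $\Ot(n)$, and each level contributes $\Ot(T(1+\tr\Sigma^{1/2}))$.

Smoothing extends the result to non-smooth losses.

\begin{corollary}\label{cor}
Suppose that the $\ell_i$ are convex and $1$-Lipschitz, and that their Moreau envelopes can be evaluated (as for the hinge and absolute losses). Let $L(w)=\frac1n\sum_i\ell_i(\ip{x_i,w})$ and $C=\frac1n\sum_ix_ix_i^\top$. For any $W,\epsilon>0$, one can find $w$ with $L(w)\le\min_{\|u\|\le W}L(u)+\epsilon$ using $\Ot(n+W\tr C^{1/2}/\epsilon)$ expected vector operations, where $\Ot$ hides logarithms of $n$, $d$ and $2+W^2\tr C/\epsilon^2$.
\end{corollary}

\section{Comparison to Existing Approaches}\label{sec:related}

The closest results use leverage scores. LiSSA-Sample \citep{ABH17} attains $\Ot(n+\sqrt{d\kappa})$ for the linear systems in Newton's method, and hence for the optimization problem once the iterates are close enough to the optimum. \citet{AKK20} attain it for least squares. They also treat losses whose second derivatives are bounded above and below, with an overhead polynomial in the ratio of the two bounds. This ratio is infinite for the Huber and smoothed hinge losses, and exponential in the margin for the logistic loss. Finer spectral bounds are known for linear systems \citep{DS25}. To our knowledge, Thm.~\ref{thm:main} is the first bound of either kind for general smooth convex losses.

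Other fast methods need particular losses. Examples are sparsification for $\ell_p$-like losses \citep{JLLS24}, and ball-constrained Newton steps for quasi-self-concordant ones \citep{CJJ20}. Interior point methods have only logarithmic dependence on conditioning. They run in time $\Ot(nd+d^{2.5})$ for linear programs and $\ell_1$ regression \citep{BLL21}, and $\Ot(nd+d^6\sqrt n)$ for losses given by self-concordant barriers \citep{LPT25}. These bounds are preferable when $\kappa$ is very large, and are incomparable to ours in general.

A separate line of work counts oracle calls only. \citet{DJL22} showed that $\Ot(n)$ gradient calls suffice when each function depends on a bounded number of coordinates, with polynomial work in between. \citet{TK26} and \citet{ZCL26} recently obtained near-optimal second-order oracle bounds for convex finite sums with Lipschitz Hessians. These results do not give iterations of cost $\Oc(d)$.

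Thm.~\ref{thm:main} is consistent with the known lower bounds. Those of \citet{WS16} concern general individual functions in high dimension. Those of \citet{AS17} require oblivious indices or a very large dimension. Our algorithm chooses indices according to the current curvature. It also stores sketches of all the data, so it is not formally in their class of linear-algebraic methods.

Several ingredients are borrowed. Nested reference points come from \citet{ZXG18}, random refresh times from \citet{KHR20}, and gradient extrapolation from \citet{LZ18}. Multiple velocities were used for damping by \citet{LSZ19}. Finding changed rows by sketching, and sampling the rest by displacement and leverage, comes from interior point methods \citep{BLSS20,BLN20}. Sketches were also combined with acceleration for matrix games by \citet{CJJS24}. Our leverage score computation follows \citet{SS11} and \citet{KLM14}, and the outer loop is a form of iterative refinement \citep{AKPS19}. What we add is Thm.~\ref{thm:single}, which bounds the work of such data structures along an accelerated trajectory, and the reduction from arbitrary losses to regular sums.

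\section{Summary and Discussion}\label{sec:summary}

We showed that for linear predictors, adapting to curvature improves the worst-case runtime of finite-sum optimization, and not only the local rate. The factor $\sqrt n$ in the accelerated rate can be replaced by $\sqrt d$, or by a smaller spectral quantity. Several questions remain:
\begin{itemize}
\item Our result concerns scalar losses of linear predictors, and does not settle the conjecture of \citet{AS17} for arbitrary individual functions. Losses of a few linear forms, as in multiclass classification, are a natural next case.
\item We do not prove a matching lower bound. Since our algorithm reads the data freely, this would be a lower bound on runtime.
\item The sketches are dense, and take $\Ot(nd)$ memory. For very sparse data, methods attaining (\ref{eq:old}) may still be faster.
\item The analysis assumes exact arithmetic, and we made no attempt to optimize its constants and logarithmic factors, which are large.
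\end{itemize}

\begin{thebibliography}{99}\small
\bibitem[Adil et al.(2019)]{AKPS19} D. Adil, R. Kyng, R. Peng, S. Sachdeva. Iterative refinement for $\ell_p$-norm regression. SODA, 2019.
\bibitem[Agarwal et al.(2017)]{ABH17} N. Agarwal, B. Bullins, E. Hazan. Second-order stochastic optimization for machine learning in linear time. JMLR, 2017.
\bibitem[Agarwal et al.(2020)]{AKK20} N. Agarwal, S. Kakade, R. Kidambi, Y. T. Lee, P. Netrapalli, A. Sidford. Leverage score sampling for faster accelerated regression and ERM. ALT, 2020.
\bibitem[Allen-Zhu(2017)]{AZ17} Z. Allen-Zhu. Katyusha: The first direct acceleration of stochastic gradient methods. STOC, 2017.
\bibitem[Arjevani and Shamir(2017)]{AS17} Y. Arjevani, O. Shamir. Oracle complexity of second-order methods for finite-sum problems. ICML, 2017.
\bibitem[van den Brand et al.(2020a)]{BLSS20} J. van den Brand, Y. T. Lee, A. Sidford, Z. Song. Solving tall dense linear programs in nearly linear time. STOC, 2020.
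\bibitem[van den Brand et al.(2020b)]{BLN20} J. van den Brand et al. Bipartite matching in nearly-linear time on moderately dense graphs. FOCS, 2020.
\bibitem[van den Brand et al.(2021)]{BLL21} J. van den Brand et al. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. STOC, 2021.
\bibitem[Carmon et al.(2020)]{CJJ20} Y. Carmon et al. Acceleration with a ball optimization oracle. NeurIPS, 2020.
\bibitem[Carmon et al.(2024)]{CJJS24} Y. Carmon, A. Jambulapati, Y. Jin, A. Sidford. A whole new ball game: A primal accelerated method for matrix games and minimizing the maximum of smooth functions. SODA, 2024.
\bibitem[Derezi\'nski and Sidford(2025)]{DS25} M. Derezi\'nski, A. Sidford. Approaching optimality for solving dense linear systems with low-rank structure. Preprint, 2025.
\bibitem[Dong et al.(2022)]{DJL22} S. Dong, H. Jiang, Y. T. Lee, S. Padmanabhan, G. Ye. Decomposable non-smooth convex optimization with nearly-linear gradient oracle complexity. arXiv:2208.03811, 2022.
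\bibitem[Jambulapati et al.(2024)]{JLLS24} A. Jambulapati, J. R. Lee, Y. P. Liu, A. Sidford. Sparsifying generalized linear models. STOC, 2024.
\bibitem[Kapralov et al.(2014)]{KLM14} M. Kapralov, Y. T. Lee, C. Musco, C. Musco, A. Sidford. Single pass spectral sparsification in dynamic streams. FOCS, 2014.
\bibitem[Kovalev et al.(2020)]{KHR20} D. Kovalev, S. Horv\'ath, P. Richt\'arik. Don't jump through hoops and remove those loops: SVRG and Katyusha are better without the outer loop. ALT, 2020.
\bibitem[Lan and Zhou(2018)]{LZ18} G. Lan, Y. Zhou. Random gradient extrapolation for distributed and stochastic optimization. SIAM J. Optim., 2018.
\bibitem[Liu et al.(2025)]{LPT25} Y. P. Liu, R. Peng, C. Tang, A. Weng, J. Yang. Adaptive matrix sparsification and applications to empirical risk minimization. Preprint, 2025.
\bibitem[Lucas et al.(2019)]{LSZ19} J. Lucas, S. Sun, R. Zemel, R. Grosse. Aggregated momentum: Stability through passive damping. ICLR, 2019.
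\bibitem[Shalev-Shwartz and Zhang(2016)]{SZ16} S. Shalev-Shwartz, T. Zhang. Accelerated proximal stochastic dual coordinate ascent for regularized loss minimization. Math. Program., 2016.
\bibitem[Spielman and Srivastava(2011)]{SS11} D. Spielman, N. Srivastava. Graph sparsification by effective resistances. SIAM J. Comput., 2011.
\bibitem[Tropp(2012)]{T12} J. Tropp. User-friendly tail bounds for sums of random matrices. Found. Comput. Math., 2012.
\bibitem[Tsedenov and Kovalev(2026)]{TK26} A. Tsedenov, D. Kovalev. An optimal second-order algorithm for finite-sum optimization under average smoothness and convexity. arXiv:2610.10495, 2026.
\bibitem[Woodworth and Srebro(2016)]{WS16} B. Woodworth, N. Srebro. Tight complexity bounds for optimizing composite objectives. NeurIPS, 2016.
\bibitem[Zhang et al.(2026)]{ZCL26} X. Zhang, L. Chen, Z. Li, J. Zhang. Near-optimal second-order convex finite-sum optimization under individual smoothness. arXiv:2610.42040, 2026.
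\bibitem[Zhou et al.(2018)]{ZXG18} D. Zhou, P. Xu, Q. Gu. Stochastic nested variance reduction for nonconvex optimization. NeurIPS, 2018.
\end{thebibliography}

\appendix
\section{Proofs}\label{app}

\subsection{Auxiliary Lemmas}

The first lemma approximates a non-negative function from below by smoothed hinges.

\begin{lemma}\label{lem:model}
Let $r:\R\to[0,\infty)$ be convex and $1$-smooth. Let $I$ be a compact interval, and let $\theta>0$ and $P\ge2$ satisfy $|I|^2+\max_Ir\le P\theta$. With $\mathrm{polylog}(P)$ operations, one can construct an explicit function
\[
\tilde r=\text{(affine function)}+\theta\sum_{k=1}^{\Oc(\log P)}\psi_k,
\]
where $\psi_k''=\rho_k^{-2}$ and each $\rho_k\ge\sqrt{\theta/20}$ is $1$-Lipschitz, such that $\tilde r\le r$ on $\R$ and $\tilde r\ge0.9r-\Oc(\theta\log^2P)$ on $I$.
\end{lemma}

\begin{proof}
Non-negativity and smoothness give $r'^2\le2r$, and hence
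\begin{equation}\label{eq:self}
r(s')\le2r(s)+(s'-s)^2\qquad\text{for all }s,s'.
\end{equation}
Take a grid on $I$ which includes its endpoints and has spacing at most $\sqrt\theta$. Consider the thresholds $y=0$ and $y=\theta(21/20)^k\le P\theta$, for $k\ge0$. For each threshold, find by binary search the leftmost grid point with $r'\ge0$ and $r\ge y$, and the rightmost one with $r'\le0$ and $r\ge y$, when these exist. Let $\bar r\le r$ be the maximum of the tangents at these $\Oc(\log P)$ points, and let
\[
\hat r(s)=\min_{s'}\{\bar r(s')+10(s-s')^2\}\le r(s).
\]

We claim that $\hat r\ge0.9r-\theta$ on $I$. If $T_p$ is the tangent at a selected point $p$, then $\hat r\ge T_p-r'(p)^2/40\ge T_p-r(p)/20$. Fix $s\in I$, and assume by symmetry that $r'(s)\ge0$. Let $y$ be the largest threshold not exceeding $r(s)$, so $y\ge\frac{20}{21}r(s)-\theta$. The corresponding leftmost point $p$ exists, and $p\le s+\sqrt\theta$. If $p\le s$, then $T_p(s)\ge r(p)$, so $\hat r(s)\ge\frac{19}{20}y$. If $p>s$, then $T_p(s)\ge r(s)-\theta/2$, and $r(p)\le2r(s)+\theta$ by (\ref{eq:self}). The claim follows in both cases.

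The function $\hat r$ is $C^1$ and piecewise quadratic. A kink of $\bar r$ at $s_0\in I$, with slopes $u_-<u_+$, yields the interval $s_0+[u_-,u_+]/20$ on which $\hat r''=20$. Elsewhere $\hat r''=0$. These intervals lie within $\Oc(\sqrt{P\theta})$ of $I$. Thus $\hat r$ is an affine function plus one term $\chi$ per interval $[m-a,m+a]$. Here $\chi$ is symmetric about $m$, $\chi(m)=0$, and $\chi'(m+z)=20\min\{z,a\}$ for $z\ge0$.

To smooth $\chi$, let $\rho_*=\sqrt{\theta/20}$ and
\[
\rho(s)=\rho_0+(|s-m|-a_0)_+,\qquad(\rho_0,a_0)=\begin{cases}(\rho_*,\,a-\rho_*)&a\ge\rho_*\\(\rho_*^2/a,\,0)&a<\rho_*.\end{cases}
\]
Define $\psi$ by $\psi''=\rho^{-2}$ and $\psi(m)=\psi'(m)=0$. Then $\theta\psi''\le20$. For $0\le z\le a_0$ we have $\theta\psi'(m+z)=20z$, and for $z\ge a_0$ we have $\theta\psi'(m+z)=20a-\theta/\rho(m+z)$. It follows that
\[
0\le\chi(s)-\theta\psi(s)\le\theta\log(1+|s-m|/\rho_*),
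\]
and the right-hand side is $\Oc(\theta\log P)$ on $I$. Replacing every $\chi$ by $\theta\psi$ gives $\tilde r$.
\end{proof}

The second lemma lets us sample rows without reading them. Given rows $\bar x_1,\ldots,\bar x_N\in\R^d$ and a query matrix $Z$ with $\Ot(1)$ columns, let $\omega_l=\|Z^\top\bar x_l\|^2+1/N$. The \emph{ideal sampler} returns each index $l$ independently, with probability
\[
p_l=\begin{cases}1&\omega_l\ge1\\1-e^{-\omega_l}\ \ (\ge\omega_l/2)&\omega_l<1.\end{cases}
\]

\begin{lemma}\label{lem:sampler}
For any $Q\ge2$, there is a data structure with the following costs, up to factors polylogarithmic in $NQ$: $\Ot(N)$ to initialize, $\Ot(1)$ to replace a row, and $\Ot(\sum_l\min\{1,\omega_l\})$ in expectation to answer a query. For any sequence of at most $Q$ adaptive requests, it can be coupled with the ideal sampler so that the answers agree and these bounds hold until a failure occurs. The probability of a failure is at most $Q^{-2}$.
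\end{lemma}

\begin{proof}
Place the rows at the leaves of a binary tree of depth $L=\max\{2,\lceil\log_2N\rceil\}$. Draw independent standard Gaussians $\pi_{r,l}$, for $r\le k=\Oc(L^2\log(NQ))$. Each node $\nu$ stores the $k$ vectors $\sum_{l\in\nu}\pi_{r,l}\bar x_l$. This gives the costs of initialization and replacement.

Applying $Z^\top$ to these vectors and averaging the squared norms, we obtain an estimate of $\omega(\nu)=\sum_{l\in\nu}\omega_l$. For fixed rows and $Z$, chi-square concentration shows that all estimates are within a factor $1\pm1/L$, except with probability $Q^{-3}$. Let $E_\nu$ be the estimate multiplied by $(1+1/L)^{3\,\mathrm{height}(\nu)}$, and use the exact value $\omega_l$ at a leaf. When the estimates are accurate, $\omega(\nu)\le E_\nu=\Oc(\omega(\nu))$, and $E_\nu$ is at least the sum of the values of its children.

Starting at the root, expand every node with $E_\nu\ge1$, and return the leaves with $\omega_l\ge1$. Every visited node with $E_\nu<1$ releases a Poisson number of particles, with mean $E_\nu$. A particle at $\nu$ moves to a child $\nu'$ with probability $E_{\nu'}/E_\nu$, and otherwise disappears. Return also the leaves reached by a particle. By Poisson splitting, the leaves with $\omega_l<1$ receive independent $\mathrm{Poisson}(\omega_l)$ counts. So the output has exactly the ideal law. Since $\min\{1,\omega(\nu)\}\le\sum_{l\in\nu}\min\{1,\omega_l\}$, the number of expanded nodes is $\Oc(L\sum_l\min\{1,\omega_l\})$, and so is the expected number of particles.

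Finally, when an algorithm interacts with the ideal sampler, its requests are independent of $\pi$. With probability $1-Q^{-2}$, the estimates are then accurate for all of them. Until the first inaccurate estimate, the two interactions can be coupled to coincide.
\end{proof}

\subsection{Proof of Thm.~\ref{thm:single}}

Write $\nabla_t=\nabla G(w_t)$, $w_{-1}=w_0$ and $\Gamma=G(w_0)-G(w^\star)$. A \emph{$j$-block} is a pair $(s,s')$ of consecutive elements of $\{t\le\tau:J_t\ge j\}$. The length of a $j$-block has mean $2^j$, and is independent of everything that happens up to and including step $s$. If $X_t$ is determined before $J_{t+1}$ is drawn, then
\begin{equation}\label{eq:avg}
2^{-j}\,\E\sum_{t<\tau}X_t=\E\sum_{j\text{-blocks }(s,s')}X_{s'-1}.
\end{equation}
Moreover, a time $s\ge1$ which is reached starts a $j$-block with probability $2^{-j}-2^{-K}\le2^{-j}\Pr(J_s<K)$. So if $X_t\ge0$ is determined before $J_t$ is drawn, then
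\begin{equation}\label{eq:anchor}
\E\sum_{t<\tau}X_{t_j}\le2^jX_0+\E\sum_{0<t<\tau}X_t.
\end{equation}
We will track
\[
B_j=\E\sum_{j\text{-blocks}}D(w_{s'},w_s),\qquad V_j=2^{-j}\,\E\sum_{t<\tau}\|v_{t+1}-v_{t_j}\|^2.
\]

\subsubsection{The Estimation Errors}

For $0<s<\tau$, let $q_s=e_s+\zeta_s$ be the error of the call defining $g_s$, and let $(s,s^+)$ be the $J_s$-block starting at $s$. Unrolling the recursion shows that $g_t-\nabla_t$ is the sum of the $q_s$ with $s\le t<s^+$. Among these, $g_t-g_{t_j}$ contains exactly those with $J_s<j$. Hence
\begin{equation}\label{eq:force}
\Phi_t=\nabla_t+c\sum_{j=1}^K(\nabla_t-\nabla_{t_j})+2h_t+\sum_{s\le t<s^+}\big(1+c(K-J_s)\big)q_s.
\end{equation}
The coefficients in the last sum are at most $17/16$.

\begin{lemma}\label{lem:work}
Let $U_j=\E\sum_{s:J_s=j}\ip{q_s,w_{s^+}-w_s}$. Then $|U_j|\le\eta(B_j+V_j+\frac54B_{j+1})$ for all $j<K$.
\end{lemma}

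\begin{proof}
The events $J_s=j$ and $J_s\ge j+1$ have the same probability. Both compare $w_s$ with the last earlier iterate of level above $j$. So the expected sum of $D(w,a)$ over the calls defining those $g_s$ with $J_s=j$ is at most $B_{j+1}$. By Assumption~\ref{as:est} with $u=w_{s^+}$, the terms $e_s$ contribute at most $\eta(B_j+B_{j+1})$ in absolute value.

For the other terms, $v_s$ is fixed before $\zeta_s$ is drawn, and $s^+-s$ is independent of both. Thus we may replace $w_{s^+}-w_s$ by $\sum_{s\le t<s^+}(v_{t+1}-v_s)$ without changing the expectation. In this sum $s=t_j$, and
\[
|\ip{\zeta_s,v_{t+1}-v_s}|\le\eta2^{-j}\|v_{t+1}-v_{t_j}\|^2+\frac{2^j}{4\eta}\|\zeta_s\|^2.
\]
The block has expected length $2^j$, so these terms contribute at most $\eta V_j+\frac\eta4B_{j+1}$.
\end{proof}

In particular,
\begin{equation}\label{eq:U}
\tfrac{17}{16}\sum_j|U_j|\le3\eta\sum_jB_j+2\eta\sum_jV_j.
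\end{equation}
Also, taking $u=w+e/\eta$ in Assumption~\ref{as:est} gives $\|e\|^2\le2\eta R$. Let $\beta_t=\ip{\nabla_t-\nabla_{t-1},v_t}$, which is at least $D(w_t,w_{t-1})$ and at least $\|\nabla_t-\nabla_{t-1}\|^2$. Conditioned on the past, we get $\E\|h_t\|^2\le(1+6\eta^2)\beta_t\le2\beta_t$.

\subsubsection{An Energy Bound}

Take the inner product of (\ref{eq:upd}) with $v_{t+1}$, move everything to the left, sum over $t<\tau$, and take expectations. Using (\ref{eq:force}), the result has four parts, whose sum is zero.

\emph{Velocities.} We have $2\ip{v_{t+1}-v_{t_j},v_{t+1}}=\|v_{t+1}-v_{t_j}\|^2+\|v_{t+1}\|^2-\|v_{t_j}\|^2$. By (\ref{eq:avg}), the last two terms telescope over $j$-blocks. Since $v_0=0$, this part is at least $16\sum_jm_jV_j+16\,\E\|v_\tau\|^2$.

\emph{Exact gradients.} We have $\ip{\nabla_t,v_{t+1}}=G(w_{t+1})-G(w_t)-D(w_{t+1},w_t)$. Over a block, therefore,
\[
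\sum_{s\le t<s'}\ip{\nabla_t-\nabla_s,v_{t+1}}=D(w_{s'},w_s)-\sum_{s\le t<s'}D(w_{t+1},w_t).
\]
So this part equals $\E G(w_\tau)-G(w_0)-\frac{17}{16}B_0+c\sum_{j\ge1}B_j$.

\emph{The terms $h_t$.} We have $2\ip{h_t,v_{t+1}}\ge2\ip{h_t,v_t}-\frac14\|h_t\|^2-4\|v_{t+1}-v_t\|^2$. The first two terms have conditional expectation at least $\frac32\beta_t$. The sum $\sum_{t<\tau}\beta_t$ dominates the divergences of all steps but the last, and $D(w_\tau,w_{\tau-1})\le\frac12\|v_\tau\|^2$. So this part is at least $\frac32B_0-\frac34\E\|v_\tau\|^2-4V_0$.

\emph{Errors.} This part equals $\sum_j(1+c(K-j))U_j$, which is bounded by (\ref{eq:U}).

Adding the four parts, and using $\eta=c/100$, we obtain
\begin{equation}\label{eq:energy}
\E\,G(w_\tau)+\frac c2\sum_{j=0}^KB_j+8\sum_{j=0}^Km_jV_j\le G(w_0).
\end{equation}

To justify the expectations, first run this argument with $\tau$ replaced by $\min\{\tau,t_{\max}\}$, counting the final, truncated blocks in $B_j$ and $U_j$. All terms are then integrable, and the same inequalities hold. Indeed, truncated lengths are still independent of the errors and have mean at most $2^j$, and the telescoped velocity terms are still non-negative. Letting $t_{\max}\to\infty$ gives (\ref{eq:energy}) by Fatou's lemma. Now $B_K<\infty$, strong convexity and (\ref{eq:avg}) imply $\E\sum_{t\le\tau}\|w_t-w_0\|^2<\infty$. So all the sums above and below are absolutely integrable without truncation.

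Inequality (\ref{eq:energy}) proves the first claim of the theorem. The expected sum of $D(w,a)$ over all calls is at most $B_0+\sum_{j\ge1}B_j\le2\Gamma/c=32K\Gamma$. The bound on the number of calls follows from $\E\tau=T$.

\subsubsection{Contraction}

Let $\bar\Ec=\frac1T\E\sum_{t<\tau}\Ec(w_t)$ and $\Xi=\frac1T\E\sum_{t<\tau}\ip{\Phi_t,w_t-w^\star}$. We bound $\Xi$ from both sides.

For the upper bound, use (\ref{eq:upd}), (\ref{eq:avg}) and summation by parts:
\begin{align*}
\Xi&=-\frac{32}T\sum_jm_j\,\E\sum_{j\text{-blocks}}\ip{v_{s'}-v_s,w_{s'-1}-w^\star}\\
&=\frac{32}T\sum_jm_j\Big(\E\sum_{t<\tau}\ip{v_{t_j},v_t}-\E\ip{v_\tau,w_{\tau-1}-w^\star}\Big).
\end{align*}
By (\ref{eq:avg}) and (\ref{eq:energy}),
\[
\E\|v_\tau\|^2=\frac1T\E\sum_{t\le\tau}\|v_t\|^2=V_K\le\frac\Gamma{512K}.
\]
For $j=K$, the inner sum vanishes because $v_0=0$. For $j<K$, it is at most $TV_K$ by (\ref{eq:anchor}). Also, $\E\|w_{\tau-1}-w^\star\|^2\le4\Gamma/\lambda+2V_K\le5\Gamma/\lambda$. By Cauchy--Schwarz and the choice of $T$,
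\[
\Xi\le32KV_K+\frac{32\cdot65K}T\sqrt{\frac{5\Gamma V_K}\lambda}\le\frac\Gamma{16}+\frac\Gamma{16}.
\]

For the lower bound, use (\ref{eq:force}). The term $\nabla_t$ contributes $\bar\Ec$. For any $s$,
\[
\ip{\nabla_t-\nabla_s,w_t-w^\star}=D(w^\star,w_t)+D(w_t,w_s)-D(w^\star,w_s).
\]
Taking $s=t_j$, and using (\ref{eq:anchor}) with $D(w^\star,\cdot)\le\Ec$, the extrapolation terms contribute at least $-cK\bar\Ec-2c\,\Ec(w_0)$. Taking $s=t-1$ and telescoping, the terms $h_t$ contribute at least $-\frac2T\Ec(w_0)$. For the errors, $\ip{q_s,w_s-w^\star}$ has mean zero and is independent of the block length given the past. Therefore, by (\ref{eq:avg}),
\[
\E\sum_{s:J_s=j}\ \sum_{s\le t<s^+}\ip{q_s,w_t-w^\star}=\E\sum_{s:J_s=j}\ \sum_{s\le t<s^+}\ip{q_s,w_{t+1}-w_s}-U_j=(2^j-1)U_j.
\]
By (\ref{eq:U}) and (\ref{eq:energy}), the errors contribute at least $-\Gamma/16$ to $\Xi$.

Since $\Gamma\le\Ec(w_0)$ and $K\ge12$, the two bounds give
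\[
\tfrac{15}{16}\bar\Ec\le\big(\tfrac3{16}+2c+\tfrac2T\big)\Ec(w_0)\le\tfrac15\Ec(w_0).
\]
Finally, (\ref{eq:avg}) gives $\E\,\Ec(w_\tau)\le\bar\Ec+\frac1T\E\,\Ec(w_\tau)$. Hence $\E\,\Ec(w_\tau)\le\frac14\Ec(w_0)$. \qed

\subsection{Proof of Thm.~\ref{thm:main}}

\subsubsection{Minimizing a Regular Sum}

Here $G$ is a regular sum as in (\ref{eq:reg}), and $\Sigma=\sum_lx_lx_l^\top$ and $\lambda$ refer to $G$. By rescaling $w$, we may assume that $\tr\Sigma+\lambda=1$, so $G$ is $1$-smooth. Let $S=\tr\Sigma^{1/2}$. The ratio $S/\sqrt\lambda$ is unaffected by the rescaling, and $1/\sqrt\lambda\le1+S/\sqrt\lambda$. We assume ideal samplers for now, charged as in Lemma~\ref{lem:sampler}. The notation $\Ot$ hides logarithms of $N$, $d$ and $1/\lambda$.

The sampler holds the rows $\bar x_l=x_l/\bar\rho_l$, for weights $\bar\rho_l\ge1$. We call the weights \emph{valid at} $a$ if each $\bar\rho_l$ is within a factor $2$ of $\rho_l(\ip{x_l,a})$. Since $\rho_l$ is $1$-Lipschitz, the Bregman divergence of $\psi_l$ for a step of length $y\rho_l(s)$ from $s$ is at least $y-\log(1+y)\ge\frac14\min\{y^2,y\}$. So if the weights are valid at $a$, then for all $u$,
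\begin{equation}\label{eq:huber}
\sum_l\min\big\{\ip{\bar x_l,u-a}^2,\ |\ip{\bar x_l,u-a}|\big\}\le16D(u,a).
\end{equation}
Let $H=\sum_l\bar x_l\bar x_l^\top\preceq\Sigma$, and define the leverage scores $\sigma_l(\gamma)=\bar x_l^\top(H+\gamma I)^{-1}\bar x_l\le1$. In terms of the eigenvalues of $H$,
\begin{equation}\label{eq:deff}
\sum_l\sigma_l(\gamma)=\sum_k\frac{\lambda_k(H)}{\lambda_k(H)+\gamma}\le\frac S{\sqrt\gamma}.
\end{equation}
Call a matrix $Z$ with $\Ot(1)$ columns \emph{$\gamma$-good} if $\sigma_l(\gamma)\le\|Z^\top\bar x_l\|^2\le\Ot(1)\,\sigma_l(\gamma)$ for all $l$. A \emph{leverage routine} takes $\gamma=4^{-j}$ with $j<K$, and returns a $\gamma$-good matrix for the current weights, at expected cost $\Ot(1+S/\sqrt\gamma)$. Its failure probability can be made smaller than any fixed inverse polynomial in $N$, $d$ and $1/\lambda$.

\begin{lemma}\label{lem:est}
Given a leverage routine, all the calls made by the method of Sec.~\ref{sec:single} can be implemented so that Assumption~\ref{as:est} holds. After an initialization of cost $\Ot(N)$, a call $\Est_j(w,a)$ has expected amortized cost $\Ot(1+D(w,a)+2^jS)$.
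\end{lemma}

\begin{proof}
Let $\gamma=4^{-j}$ and $\delta=\eta^2\gamma/(10^5N^2)$. Let $M=C\eta^{-2}\log(2N/\delta)$, for a large constant $C$. Suppose that the weights are valid at $a$, and put $z_l=\ip{\bar x_l,w-a}$. A call proceeds as follows.
\begin{enumerate}
\item Query the sampler with $\sqrt M(w-a)$, and extract from the answer the set $A=\{l:Mz_l^2\ge1\}$. For $l\in A$, reset $\bar\rho_l$ to $\rho_l(\ip{x_l,w})$.
\item Obtain $Z$ from the leverage routine, using the new weights. Query the sampler with $\sqrt M[\,w-a,\,Z\,]$, and add $A$ to the answer. Let $p_l$ be the resulting inclusion probabilities, so $p_l=1$ on $A$.
\item Return $\lambda(w-a)+\sum_{l\text{ included}}p_l^{-1}\big(\psi_l'(\ip{x_l,w})-\psi_l'(\ip{x_l,a})\big)x_l$.
\end{enumerate}
The cost bound follows from Lemma~\ref{lem:sampler}, (\ref{eq:huber}) and (\ref{eq:deff}). A failure of the leverage routine adds at most $\Ot(N)$, with negligible probability.

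\emph{Validity of the weights.} We initialize the weights exactly at $w_0$, and keep their changes on a stack. After computing $h_t$, we undo the changes made by that call. Before computing $g_t$, we undo those made since $g_p$ was computed. Each change is undone at most once. The calls on the stack follow a chain of strictly decreasing levels, possibly followed by a call for $h_t$, so there are at most $K+1$ of them. Each call either makes a weight exact, or changes $\rho_l/\bar\rho_l$ by a factor in $1\pm2/\sqrt M$. Since $M\ge100(K+1)^2$, the weights are valid at $a$ when a call starts, and at $w$ after its first step. From now on, $\bar x_l$, $H$ and $\sigma_l=\sigma_l(\gamma)$ refer to the new weights.

\emph{The error.} For $l\notin A$, we have $\rho_l\ge\bar\rho_l/3$ between $\ip{x_l,a}$ and $\ip{x_l,w}$. Conditioned on $Z$, the error is therefore $q=\sum_{l\notin A}\chi_l\bar x_l$, where the $\chi_l$ are independent and centered, and
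\[
|\chi_l|\le9|z_l|/p_l,\qquad\E\chi_l^2\le81z_l^2/p_l.
\]
They vanish when $p_l=1$. Moreover, $\sum_{l\notin A}z_l^2\le16D(w,a)$ by (\ref{eq:huber}). Define
\[
\xi_i=\bar x_i^\top(H+\gamma I)^{-1}q,\qquad\zeta=\gamma(H+\gamma I)^{-1}q.
\]
Then $q=\sum_i\xi_i\bar x_i+\zeta$, and $\|\xi\|^2+\|\zeta\|^2/\gamma=q^\top(H+\gamma I)^{-1}q$.

Suppose that $Z$ is good. Then $p_l\ge\frac M2(z_l^2+\sigma_l)\ge M|z_l|\sqrt{\sigma_l}$ whenever $p_l<1$. Hence
\[
\E\big[\|\xi\|^2+\|\zeta\|^2/\gamma\big]=\sum_l\sigma_l\,\E\chi_l^2\le\frac{162\cdot16}MD(w,a).
\]
Next, $\xi_i=\sum_l\Pi_{il}\chi_l$, where $\Pi_{il}=\bar x_i^\top(H+\gamma I)^{-1}\bar x_l$ satisfies $|\Pi_{il}|\le\sqrt{\sigma_l}$ and $\sum_l\Pi_{il}^2\le1$. Each summand is at most $9/M$ in absolute value, and the total variance is at most $162/M$. By Bernstein's inequality, $\|\xi\|_\infty\le\eta/32$ except with probability $\delta/2$.

If this fails or $Z$ is not good, which has total probability at most $\delta$, redefine $\xi=0$ and $\zeta=q$. Since $p_l\ge1/(2N)$ and $\sum_l\|\bar x_l\|^2\le1$, we always have $\|q\|\le72N\sqrt{D(w,a)}$. So overall,
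\[
\E\big[\|\xi\|^2+\|\zeta\|^2/\gamma\big]\le\tfrac14\eta^2D(w,a).
\]
Now subtract from $\xi$ and $\zeta$ their means. As $\E q=0$, this preserves the decomposition of $q$. It also preserves the last bound, and leaves $\|\xi\|_\infty\le\eta/16$.

Set $e=\sum_i\xi_i\bar x_i$ and $R=4\|\xi\|^2/\eta$. For any real $y$, we have $|\xi_iy|\le\frac\eta{16}\min\{y^2,|y|\}+4\xi_i^2/\eta$. Taking $y=\ip{\bar x_i,u-w}$, summing, and using (\ref{eq:huber}) at $w$, we get $|\ip{e,u-w}|\le\eta D(u,w)+R$. This verifies Assumption~\ref{as:est}.
\end{proof}

\begin{lemma}\label{lem:solve}
Given a leverage routine, a point $w_0$ with $G(w_0)-\min G\le\Gamma$, and $\delta\in(0,1/2)$, one can find $w$ with $\E[G(w)-\min G]\le\delta\Gamma$, at expected cost $\Ot\big((N+\Gamma+S/\sqrt\lambda)\log(1/\delta)\big)$.
\end{lemma}

\begin{proof}
By Thm.~\ref{thm:single} and Lemma~\ref{lem:est}, one run of the method has expected cost $\Ot(N+\Gamma+T(1+S))$. This is $\Ot(N+\Gamma+S/\sqrt\lambda)$, because $T=\Ot(1/\sqrt\lambda)$ and $1+S=\Oc(S+\sqrt\lambda)$. Restart the method from its output $\Oc(\log(1/\lambda\delta))$ times. The expected suboptimality never increases, so the same cost bound applies to each run. Each run divides the expectation of $\Ec$ by $4$. Since $G-\min G\le\Ec\le2(G-\min G)/\lambda$, the result follows.
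\end{proof}

It remains to construct the leverage routine. It uses Lemma~\ref{lem:solve}, but only on quadratics for which good matrices are already available, so there is no further recursion.

\begin{lemma}\label{lem:lev}
A leverage routine exists.
\end{lemma}

\begin{proof}
We use the following consequence of the matrix Chernoff bound \citep{T12}. Suppose that each row $\bar x_l$ is kept independently with probability $p_l\ge\min\{1,C\sigma_l(\gamma)\log(2d/\delta)\}$, and is rescaled by $p_l^{-1/2}$. Then with probability $1-\delta$, the resulting matrix $Y$ satisfies
\begin{equation}\label{eq:spars}
\tfrac12(H+\gamma I)\preceq Y^\top Y+\gamma I\preceq2(H+\gamma I).
\end{equation}

For $i=0,\ldots,j$ and $\gamma_i=4^{-i}$, we construct a matrix $Y_i$ satisfying (\ref{eq:spars}) at $\gamma_i$, and a matrix $Z_i$ with
\[
\sigma_l(\gamma_i)\le\|Z_i^\top\bar x_l\|^2\le50\,\sigma_l(\gamma_i)\qquad\text{for all }l.
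\]
The matrix $Y_0$ is empty, which suffices because $H\preceq I$. For $i\ge1$, we have $\sigma_l(\gamma_i)\le4\sigma_l(\gamma_{i-1})$. So we obtain $Y_i$ by querying the sampler with an $\Ot(1)$ multiple of $Z_{i-1}$. By (\ref{eq:deff}), the expected number of its rows, $N_i$, is $\Ot(1+S/\sqrt{\gamma_i})$.

Let $A_i=Y_i^\top Y_i+\gamma_iI$. Draw $k=\Ot(1)$ independent vectors $b_r\sim\mathcal N(0,A_i)$, each from a Gaussian combination of the rows of $Y_i$ and one Gaussian vector. Then $A_i^{-1}b_r\sim\mathcal N(0,A_i^{-1})$. With high probability, $\frac1k\sum_r\ip{\bar x_l,A_i^{-1}b_r}^2$ is within a factor $2$ of $\|\bar x_l\|^2_{A_i^{-1}}$, for all $l$. If $\|y_r-A_i^{-1}b_r\|_{A_i}\le0.1$, then replacing $A_i^{-1}b_r$ by $y_r$ changes each inner product by at most $0.1\|\bar x_l\|_{A_i^{-1}}$. Thus $Z_i=3k^{-1/2}[y_1,\ldots,y_k]$ is as required.

To compute $y_r$ for $i\ge1$, we minimize $\frac12\|Y_iy\|^2+\frac{\gamma_i}2\|y\|^2-\ip{b_r,y}$. This is a regular sum with $\rho\equiv1$, whose weights never change. By linearity we may scale $b_r$ so that the suboptimality at $0$ is at most $1$, and solve to inverse polynomial accuracy. In the present units, Lemma~\ref{lem:solve} needs $\gamma'$-good matrices for the rows of $Y_i$, for values $\gamma'\ge\gamma_i/\Ot(1)$. Given $\gamma'$, let $i'<i$ be the largest index with $\gamma_{i'}\ge\gamma'$, or $i'=0$ if there is none. By (\ref{eq:spars}) and $H\preceq I$, the matrices
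\[
Y_i^\top Y_i+\gamma'I\qquad\text{and}\qquad\frac{\gamma'}{\gamma_{i'}}(H+\gamma_{i'}I)
\]
agree up to an $\Ot(1)$ factor in the Loewner order. The rows of $Y_i$ are multiples of the $\bar x_l$, so a known multiple of $Z_{i'}$ is $\gamma'$-good for them.

Lemma~\ref{lem:solve} and Markov's inequality now give $y_r$ with high probability, at expected cost $\Ot(1+N_i+\tr(Y_i^\top Y_i)^{1/2}/\sqrt{\gamma_i})$. The matrix $Y_i^\top Y_i$ has at most $N_i$ non-zero eigenvalues. By (\ref{eq:spars}) and $H\preceq\Sigma$, it follows that
\[
\tr(Y_i^\top Y_i)^{1/2}\le\sqrt2\,(S+N_i\sqrt{\gamma_i}).
\]
So stage $i$ costs $\Ot(1+S/\sqrt{\gamma_i})$, and summing over $i\le j$ gives the claimed cost.

All failure probabilities can be made inverse polynomial at logarithmic cost. Even after a failure, $N_i\le N$ and $\tr Y_i^\top Y_i\le2N$, so the expected cost remains polynomial. Failures therefore contribute negligibly to the expected cost.
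\end{proof}

\subsubsection{From Regular Sums to Arbitrary Losses}

We return to the notation of (\ref{eq:obj}). By rescaling the $x_i$ and the arguments of the losses, we may assume that $\mu=1$. This leaves $\Sigma$ unchanged.

We maintain a point $w_0$ and affine functions $L_i\le\ell_i$. Define
\[
F_-(w)=\frac1n\sum_iL_i(\ip{x_i,w})+\frac\lambda2\|w\|^2,\qquad\Delta=F(w_0)-\min F_-.
\]
The gap $\Delta$ bounds the suboptimality of $w_0$, and can be computed with $\Oc(n)$ operations. Initially, $w_0=0$ and the $L_i$ are the tangents at $0$, so
\[
\Delta=\|\nabla F(0)\|^2/(2\lambda)\le(1+\kappa)(F(0)-\min F).
\]
It thus suffices to halve $\Delta$ at expected cost $\Ot(n+\tr\Sigma^{1/2}/\sqrt\lambda)$, and to do so $\lceil\log_2((1+\kappa)/\epsilon)\rceil$ times.

Let $r_i=\ell_i-L_i\ge0$ and $r(w)=\frac1n\sum_ir_i(\ip{x_i,w})$, so $F=F_-+r$. Let $\mathcal B$ be the ball of radius $2\sqrt{\Delta/\lambda}$ around the minimizer of $F_-$. It contains $w_0$, and $F_-=\min F_-+2\Delta$ on its boundary. The interval $I_i=\{\ip{x_i,w}:w\in\mathcal B\}$ satisfies $|I_i|^2\le16n\kappa\Delta$. Also $r_i(\ip{x_i,w_0})\le n\Delta$, so (\ref{eq:self}) gives $\max_{I_i}r_i\le2n\Delta+|I_i|^2$.

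Apply Lemma~\ref{lem:model} to each $r_i$ on $I_i$, with $\theta=\Delta/(C\log^2(2n(1+\kappa)))$ for a sufficiently large constant $C$. Let $\tilde F(w)=F_-(w)+\frac1n\sum_i\tilde r_i(\ip{x_i,w})$. Then
\begin{equation}\label{eq:sand}
\tilde F\le F\ \text{ on }\R^d,\qquad\tilde F\ge F_-+0.9r-0.01\Delta\ \text{ on }\mathcal B.
\end{equation}
On the boundary of $\mathcal B$, this gives $\tilde F\ge\min F_-+1.99\Delta\ge\tilde F(w_0)+0.99\Delta$. By convexity, every point with $\tilde F\le\tilde F(w_0)+0.01\Delta$ lies in $\mathcal B$. In particular, $\tilde F(w_0)-\min\tilde F\le1.01\Delta$.

Up to an additive constant, $G=n\tilde F/\theta$ is a regular sum with rows $\sqrt{20/\theta}\,x_i$, each repeated $\Ot(1)$ times. It has $N=\Ot(n)$ terms, and its suboptimality at $w_0$ is $\Ot(n)$. Its matrix $\Sigma_G$ and regularization parameter $\lambda_G$ satisfy $\Sigma_G/\lambda_G\preceq\Ot(1)\,\Sigma/\lambda$. By Lemmas~\ref{lem:solve} and~\ref{lem:lev}, smoothness and Markov's inequality, we find with probability $0.9$ a point $\hat w$ such that
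\begin{equation}\label{eq:test}
\|\nabla\tilde F(\hat w)\|^2/(2\lambda)\le0.01\Delta,
\end{equation}
at expected cost $\Ot(n+\tr\Sigma^{1/2}/\sqrt\lambda)$.

So far we have used ideal samplers. Let $Q$ be a sufficiently large polynomial in $n$, $d$ and $2+\kappa$. Implement every sampler by Lemma~\ref{lem:sampler}, and abort an attempt after $Q$ operations. At most $Q$ samplers are created, so the probability that any of them fails is at most $1/Q$. This adds $\Oc(1)$ to the expected cost, and an attempt still succeeds with probability at least $1/2$. We test (\ref{eq:test}) directly, and repeat until it holds.

Given (\ref{eq:test}), strong convexity yields $\tilde F(\hat w)\le\min\tilde F+0.01\Delta$, so $\hat w\in\mathcal B$. By (\ref{eq:sand}),
\[
0.9\,r(\hat w)\le\tilde F(\hat w)-\min F_-+0.01\Delta\le1.02\Delta,
\]
and hence
\[
F(\hat w)-\tilde F(\hat w)\le0.1\,r(\hat w)+0.01\Delta\le0.13\Delta.
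\]
Take $\hat w$ as the new point, and the tangent of $L_i+\tilde r_i$ at $\ip{x_i,\hat w}$ as the new $L_i$. This tangent lies below $\ell_i$, since $L_i+\tilde r_i$ is convex and at most $\ell_i$. The new $F_-$ has the same value and gradient as $\tilde F$ at $\hat w$, and its Hessian is $\lambda I$. Its minimum is therefore $\tilde F(\hat w)-\|\nabla\tilde F(\hat w)\|^2/(2\lambda)$. The new gap is at most $0.14\Delta$, which completes the proof. \qed

\subsection{Proof of Corollary~\ref{cor}}

Replace each $\ell_i$ by its Moreau envelope $\min_{s'}\{\ell_i(s')+(s-s')^2/(2\epsilon)\}$. This function is $1$-Lipschitz and $(1/\epsilon)$-smooth, and lies between $\ell_i-\epsilon/2$ and $\ell_i$. Set $\lambda=\epsilon/(2W^2)$, so the regularizer is at most $\epsilon/4$ on $\{\|u\|\le W\}$. It then suffices to solve (\ref{eq:obj}) to additive error $\epsilon/4$. The initial suboptimality is at most $\|\nabla F(0)\|^2/(2\lambda)\le W^2\tr C/\epsilon$, and $\tr\Sigma^{1/2}/\sqrt\lambda=\sqrt2\,W\tr C^{1/2}/\epsilon$. The claim follows from Thm.~\ref{thm:main}. \qed

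\end{document}
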